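\documentclass[11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\Sh}{\operatorname{Sh}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{defn}{Definition}[section]
\newtheorem{eg}{Example}[section]
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}
\title[Online scheduling on related machines]{A potential-based analysis of online scheduling on related machines}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Online scheduling, related machines, competitive ratio, convex order, shadows}

\begin{abstract}
Jobs arrive one at a time and must be scheduled irrevocably on machines of different speeds, with the aim of minimising the makespan. When preemption is allowed, Ebenlendr, Jawor and Sgall (Algorithmica 53:504--522, 2009) found an optimal online algorithm for each vector of speeds, but its worst competitive ratio was only known to lie between $2.112$ and $e$. We prove that this ratio equals $e$, and that for $m$ machines it is $e-(\log m)^{-2+o(1)}$. Without preemption we reduce the deterministic upper bound from $5.828$ to $4.858$. We also raise the deterministic lower bound from $2.564$ to $2.73$ and the randomised one from $2$ to $e$.

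The upper bounds are phrased using analogues of the description, in martingale transport, of a \textit{shadow} as a potential minus the hull of a difference of potentials.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Machines are called \textit{related} if they have speeds $s_1\geq\dots\geq s_m>0$ and a job of size $p$ needs time $p/s_i$ on machine $i$. In a \textit{non-preemptive} schedule each job is assigned to one machine. In a \textit{preemptive} schedule a job may be cut into finitely many pieces, which may use different machines but must not overlap in time. In both cases a machine runs at most one job at a time, and the \textit{makespan} is the time at which all work is complete.

An \textit{online} algorithm knows the speeds and receives the sizes $p_1,p_2,\dots$ in turn. It must fix the whole schedule of a job before it learns whether there is another. It is \textit{$R$-competitive} if on every finite sequence its makespan is at most $R$ times the optimal makespan in the same model. For a randomised algorithm we use the expected makespan on a sequence fixed in advance. The basic question is how small $R$ can be if it has to serve for all $m$ and all speeds.

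\textbf{Literature Review.} For preemptive scheduling on identical machines the answer is $e/(e-1)$, by Chen, van Vliet and Woeginger \cite{CVW}. For related machines Epstein and Sgall \cite{EpS} proved a lower bound of $2$, valid for randomised algorithms with or without preemption. Ebenlendr and Sgall \cite{ES09} gave a randomised $e$-competitive preemptive algorithm. Ebenlendr, Jawor and Sgall \cite{EJS} then constructed a deterministic preemptive algorithm that is optimal for every vector of speeds, even among randomised algorithms. Its ratio is the value of a linear program whose coefficients are the speeds, and they left open the supremum of this value. Numerical optimisation gave the lower bounds $2.054$ in \cite{EJS} and $2.112$ in Ebenlendr \cite{Eb}, while the upper bound stayed at $e$.

Without preemption, Aspnes et al.\ \cite{AAFPW} obtained the ratio $8$ by doubling a guess of the optimum and using the slowest machine on which a job fits. Berman, Charikar and Karpinski \cite{BCK} improved this to $3+\sqrt8\approx5.828$, and to $4.311$ with randomisation. Ebenlendr and Sgall \cite{ES15} proved the deterministic lower bound $2.564$. These are the best bounds known to us. In a neighbouring model the machines are linearly ordered and each job is restricted to an initial segment. There Bar-Noy, Freund and Naor \cite{BFN} showed that the optimal ratio for divisible jobs is $e$, and obtained $e+1$ for indivisible jobs by rounding. Our treatment of the non-preemptive problem uses both of these ideas.

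A related construction appears in a different subject. The \textit{shadow} of a measure $\mu$ in a larger measure $\nu$, introduced by Beiglb\"ock and Juillet \cite{BJ}, is the least dispersed part of $\nu$ that a martingale started from $\mu$ can reach. With $P_\eta(x)=\int(x-y)^+\eta(dy)$, its potential is
\begin{equation}\label{eq:source}
P_\nu-(P_\nu-P_\mu)^c,
\end{equation}
where the superscript denotes the convex hull. This is due to Beiglb\"ock, Hobson and Norgilas \cite{BHN}. Bayraktar, Deng and Norgilas \cite{BDN} showed that the formula persists for supermartingales, and used it to build a coupling by embedding $\mu$ portion by portion. The hull is the largest potential that can be left over, so each portion can be placed without knowledge of the later ones. An online scheduler needs exactly this property.

\textbf{Our contribution.} Our first result settles the preemptive problem. All logarithms are natural.

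\begin{thm}\label{thm:pre}
Suppose that preemption is allowed.
\begin{enumerate}
\item[(i)] For any $m$ speeds there is a deterministic online algorithm with competitive ratio
\[
\exp\Big(1-\frac{\pi^2}{2(4+\log m)^2}\Big).
\]
\item[(ii)] There is an absolute constant $K_0$ such that, for every sufficiently large $m$ and a suitable choice of $m$ speeds, no randomised online algorithm has a competitive ratio smaller than
\[
e-K_0\Big(\frac{\log\log m}{\log m}\Big)^2.
\]
\end{enumerate}
In particular, the optimal competitive ratio over all systems of related machines is $e$, for deterministic and for randomised algorithms.
\end{thm}

By (i) the limit is approached very slowly, so it cannot be seen in computations with a moderate number of machines.

\begin{thm}\label{thm:non}
Suppose that preemption is not allowed, and let $\varphi=(1+\sqrt5)/2$.
\begin{enumerate}
\item[(i)] There is a deterministic polynomial-time online algorithm with competitive ratio $\varphi^2e^{1/\varphi}<4.858$ for all speeds.
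\item[(ii)] If a randomised algorithm is $R$-competitive for all speeds, then $R\geq e$.
\item[(iii)] If a deterministic algorithm is $R$-competitive for all speeds, then $R\geq2.73$.
\end{enumerate}
\end{thm}

Since $2.73>e$, preemption strictly lowers the optimal deterministic ratio. We do not determine the non-preemptive constants, and we do not improve the randomised upper bound $4.311$.

Both upper bounds are phrased using analogues of \eqref{eq:source}. With preemption, the capacity left by a job is a convex hull with integer slopes. Iterating this formula recovers the feasibility criterion behind \cite{EJS}, and we then find the best constant in that criterion. Without preemption, the relevant order is stochastic dominance and the convex hull becomes a monotone hull. We form one shadow for every possible guess of the optimum and average their potentials. The average controls a simple rule that uses no doubling. The lower bounds come from instances with many scales of speed, in which a capacity constraint is almost tight at every stage.

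Section \ref{sec:prelim} introduces the potentials and the hulls, and Section \ref{sec:shadow} constructs the shadows. The two theorems are proved in Section \ref{sec:main}. Two auxiliary lemmas are proved in the appendix.

\section{Preliminaries}\label{sec:prelim}
\subsection{Schedules and convex order}
Set $s_i=0$ for $i>m$, and let $S_k=s_1+\dots+s_k$, with $S_0=0$. A finite non-negative vector $v$ is always padded with zeros. Let $V_v(k)$ be the sum of its $k$ largest entries, and define its \textit{potential} by
\[
C_v(x)=\sum_i(v_i-x)^+,\qquad x\geq0.
\]
These two functions determine each other:
\begin{equation}\label{eq:legendre}
V_v(k)=\min_{x\geq0}\{C_v(x)+kx\},\qquad C_v(x)=\max_{k=0,1,\dots}\{V_v(k)-kx\}.
\end{equation}
The only scheduling result that we use without proof is the formula for the offline optimum.

\begin{lem}[Horvath, Lam and Sethi \cite{HLS}; Gonzalez and Sahni \cite{GS}]\label{lem:opt}
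The optimal preemptive makespan of a vector $p$ of jobs is $\max_{k\geq1}V_p(k)/S_k$.
\end{lem}

By \eqref{eq:legendre}, the jobs can therefore be completed by time $T$ if and only if $C_p\leq C_{Ts}$. This is the increasing convex order between the job sizes and the machine capacities.

In a non-preemptive schedule, the \textit{work} of a machine is the total size of its jobs, and its \textit{load} is its work divided by its speed. Idle time is useless in that model, so the makespan is the largest load.

\subsection{Two hulls}
For $f:[0,\infty)\to\R$ bounded below, put
\[
f^*(k)=\inf_{x\geq0}\{f(x)+kx\},\qquad f^c(x)=\sup_{k=0,1,\dots}\{f^*(k)-kx\}.
\]
From now on $f^c$ denotes this \textit{integer convex hull}, the upper envelope of the affine minorants of $f$ with slopes $0,-1,-2,\dots$.

For $f:\{0,\dots,m\}\to\R$, the \textit{monotone hull} is the largest non-decreasing minorant,
\[
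f^\uparrow(k)=\min_{k\leq l\leq m}f(l).
\]

\section{The shadow of a job}\label{sec:shadow}
\subsection{The shadow with preemption}
We first remove one job from a vector of capacities.

\begin{lem}\label{lem:hull}
Let $v$ be non-increasing and let $0<p\leq v_1$. Choose $i$ with $v_i\geq p>v_{i+1}$, and obtain $v'$ from $v$ by replacing the two entries $v_i,v_{i+1}$ with the single entry $v_i+v_{i+1}-p$. Then
\begin{equation}\label{eq:hull}
V_{v'}(k)=\min\{V_v(k),\,V_v(k+1)-p\}\qquad\text{and}\qquad C_{v'}=(C_v-C_p)^c,
\end{equation}
where $C_p(x)=(p-x)^+$.
\end{lem}
\begin{proof}
The new entry lies in $[v_{i+1},v_i]$, so $v'$ is non-increasing. If $k<i$, then $V_{v'}(k)=V_v(k)$ and $v_{k+1}\geq p$. If $k\geq i$, then $V_{v'}(k)=V_v(k+1)-p$ and $v_{k+1}<p$. This proves the first identity. Since
\[
(C_v-C_p)(x)=\min\{C_v(x),\,C_v(x)+x-p\},
\]
it follows from \eqref{eq:legendre} that $(C_v-C_p)^*=V_{v'}$, and hence that $(C_v-C_p)^c=C_{v'}$.
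\end{proof}

The job thus consumes the potential $C_v-(C_v-C_p)^c$, as in \eqref{eq:source}. To realise this in a schedule we splice machines together, following \cite{GS,ES09}.

A \textit{track} on $[0,\tau)$ is a step function that selects, at each time, either one machine or nothing. Its \textit{capacity} is the integral of the selected speed. We maintain a sequence of tracks, all but finitely many of them empty. No two tracks select the same machine at the same time, and no track selects a machine while it runs a job that has already been placed.

\begin{defn}[Shadow rule]\label{def:rule}
Let $0=\tau_0\leq\tau_1\leq\cdots$ be deadlines, where $\tau_j$ is known when job $j$ arrives. On its arrival, number the tracks in order of decreasing capacity. For $i\leq m$ continue track $i$ on machine $i$ during $[\tau_{j-1},\tau_j)$, and leave the other tracks empty during this interval. Let $v$ be the resulting non-increasing vector of capacities.

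If $p_j>v_1$, the rule fails. Otherwise choose $i$ with $v_i\geq p_j>v_{i+1}$. Run the job along track $i$ on $[0,t)$ and along track $i+1$ on $[t,\tau_j)$, with $t$ chosen so that it receives work $p_j$. Join the unused parts of these two tracks into one track.
\end{defn}

A suitable $t$ exists because the work varies continuously from $v_{i+1}$ to $v_i$. The new capacities form the vector $v'$ of Lemma \ref{lem:hull}.

\begin{eg}
Let $s=(2,1)$, $\tau_1=\tau_2=1$ and $p_1=p_2=3/2$. After the first job the shadow rule leaves a track of capacity $3/2$, so the second job fits. If the first job ran on the fast machine alone, the second could receive work at most $5/4$.
\end{eg}

\subsection{Iterated shadows}
The next statement is essentially known. Its necessity part is the counting argument of \cite{EpS}, and its sufficiency part underlies \cite{EJS}. We include the short derivation from \eqref{eq:hull}.

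\begin{prop}\label{prop:iterate}
For jobs $p_1,\dots,p_n$ and deadlines $0=\tau_0\leq\tau_1\leq\dots\leq\tau_n$, the following are equivalent:
\begin{enumerate}
\item[(i)] some preemptive schedule completes each job $j$ by time $\tau_j$;
\item[(ii)] whenever $n\geq j_1>\dots>j_d\geq1$,
\begin{equation}\label{eq:criterion}
\sum_{i=1}^dp_{j_i}\leq\sum_{i=1}^ds_i\tau_{j_i};
\end{equation}
\item[(iii)] the shadow rule does not fail.
\end{enumerate}
\end{prop}
\begin{proof}
For $J=\{j_1>\dots>j_d\}$, write $p(J)$ for the total size of the jobs in $J$, and put $J_t=\#\{j\in J:j\geq t\}$. Since $S_{J_t}=\sum_{i:\,j_i\geq t}s_i$, we have
\begin{equation}\label{eq:abel}
\sum_{t}(\tau_t-\tau_{t-1})S_{J_t}=\sum_{i=1}^ds_i\tau_{j_i}.
\end{equation}
Under (i), at most $J_t$ jobs of $J$ run at any moment of $(\tau_{t-1},\tau_t)$, at total speed at most $S_{J_t}$. This gives (ii). Clearly (iii) implies (i).

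Assume (ii). Let $V_j(k)$ be the sum of the $k$ largest capacities after job $j$ has been placed, with $V_0=0$. Write $\Delta_j=\tau_j-\tau_{j-1}$. As long as the rule has not failed, Lemma \ref{lem:hull} gives
\[
V_j(k)=\min\big\{V_{j-1}(k)+\Delta_jS_k,\ V_{j-1}(k+1)+\Delta_jS_{k+1}-p_j\big\}.
\]
By induction,
\[
V_j(k)=\min_{J\subseteq\{1,\dots,j\}}\Big\{\sum_{t\leq j}\Delta_tS_{k+J_t}-p(J)\Big\},
\]
the two terms of the recursion corresponding to $j\notin J$ and $j\in J$. If the first $j-1$ jobs have been placed, then the largest capacity offered to job $j$ exceeds $p_j$ by
\[
V_{j-1}(1)+\Delta_jS_1-p_j=\min_{j\in J\subseteq\{1,\dots,j\}}\Big\{\sum_{t\leq j}\Delta_tS_{J_t}-p(J)\Big\}.
\]
This is non-negative by \eqref{eq:criterion} and \eqref{eq:abel}, so job $j$ is placed too.
\end{proof}

\subsection{The first-order shadow}
Without preemption, a deadline confines each job to an initial segment of the machines. Think of $N(k)$ as the capacity of the $k$ fastest machines and of $M(k)$ as the work confined to them. The following counterpart of \eqref{eq:source} is the work that these machines carry when divisible jobs are pushed as far as possible towards the slow end. Shadows for stochastic dominance also appear in Nutz and Wang \cite{NW}.

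\begin{defn}
For non-decreasing functions $0\leq M\leq N$ on $\{0,\dots,m\}$ with $N(0)=0$, let
\[
\Sh^N(M)=N-(N-M)^\uparrow.
\]
\end{defn}

\begin{lem}\label{lem:first}
The function $\Sh^N(M)$ has the following properties.
\begin{enumerate}
\item[(i)] It vanishes at $0$, and $\Sh^N(M)(l)-\Sh^N(M)(k)\leq N(l)-N(k)$ for $k\leq l$.
\item[(ii)] If $M\leq M'\leq N$ with $M'$ non-decreasing, then $\Sh^N(M)\leq\Sh^N(M')$. Also $\Sh^N(0)=0$.
\item[(iii)] If in addition $M'=M+p$ on $\{\kappa,\dots,m\}$ for a constant $p$, then $\Sh^N(M')=\Sh^N(M)+p$ on this set.
\end{enumerate}
\end{lem}
\begin{proof}
The function $N-M$ is non-negative and vanishes at $0$. Its monotone hull therefore vanishes at $0$, and it is non-decreasing. This gives (i). Parts (ii) and (iii) follow from
\[
\Sh^N(M)(k)=\max_{l\geq k}\{M(l)-N(l)+N(k)\}.\qedhere
\]
\end{proof}

\section{The competitive ratios}\label{sec:main}
\subsection{Proof of Theorem \ref{thm:pre}}
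Let $T_j$ be the optimal preemptive makespan of the first $j$ jobs. It is non-decreasing in $j$ and is known when job $j$ arrives.

\subsubsection{The upper bound}
Put
\[
b=\frac{\pi}{4+\log m},\qquad a=b\cot b,\qquad r=e^a\,\frac{\sin b}{b}.
\]
The inequalities $b\cot b\leq1-b^2/3$ and $(\sin b)/b\leq e^{-b^2/6}$ give $r\leq e^{1-b^2/2}$. It therefore suffices to show that the shadow rule with deadlines $\tau_j=rT_j$ never fails. We verify \eqref{eq:criterion}.

Fix $j_1>\dots>j_d$. Let $q_i=p_{j_i}$ and $\omega_i=T_{j_i}$ for $i\leq d$, and let $q_i=\omega_i=0$ for $i>d$. Write $Q=\sum_iq_i$. The jobs $j_i,j_{i+1},\dots$ are among the first $j_i$ jobs, so Lemma \ref{lem:opt} yields
\begin{equation}\label{eq:block}
q_i+\dots+q_l\leq\omega_iS_{l-i+1}\leq\omega_iS_l,\qquad i\leq l.
\end{equation}
Define step functions $G$ and $\omega$ on $(0,\infty)$ by
\[
G(x)=q_1+\dots+q_{i-1},\quad\omega(x)=\omega_i\qquad\text{for }S_{i-1}<x\leq S_i,\ i\leq m,
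\]
and by $G(x)=Q$, $\omega(x)=0$ for $x>S_m$. Then
\begin{equation}\label{eq:G}
G(y)-G(x)\leq\omega(x)\,y,\qquad0<x\leq y.
\end{equation}
Indeed, this is trivial if $x$ and $y$ belong to the same step. Otherwise let $S_{i-1}<x\leq S_i$. If $S_l<y\leq S_{l+1}$ with $i\leq l<m$, apply \eqref{eq:block}. If $y>S_m$, apply \eqref{eq:block} with $l\geq\max(d,m)$.

We average \eqref{eq:G} along an exponentially weighted sine. Such functions are familiar from other problems with a logarithmic finite-size correction, see Brunet and Derrida \cite{BD}. Let
\[
u(\theta)=s_1e^{a(\theta-1)}\frac{\sin b\theta}{\sin b},\qquad\Theta=\frac\pi b-2=2+\log m.
\]
The addition formula for the sine gives
\begin{equation}\label{eq:delay}
u(\theta+1)=ru'(\theta).
\end{equation}
Hence $u$ is strictly increasing on $[0,\Theta+1]$, with $u(0)=0$ and $u(1)=s_1$. Since $a\geq\cos b\geq1-b^2/2$,
\[
a(\Theta-1)\geq1+\log m-\tfrac12b(\pi-3b)\geq1+\log m-\frac{\pi^2}{24}\geq\log m.
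\]
As $b\leq\pi/4$, it follows that $u(\Theta)=2s_1e^{a(\Theta-1)}\cos b\geq ms_1\geq S_m$. Thus $G\circ u$ equals $0$ on $(0,1]$ and equals $Q$ on $(\Theta,\Theta+1]$. By \eqref{eq:G} and \eqref{eq:delay},
\[
Q=\int_0^\Theta\big\{G(u(\theta+1))-G(u(\theta))\big\}\,d\theta
\leq r\int_0^\Theta\omega(u(\theta))u'(\theta)\,d\theta=r\sum_is_i\omega_i.
\]
This is \eqref{eq:criterion}, and Theorem \ref{thm:pre}(i) follows from Proposition \ref{prop:iterate}.

\subsubsection{The lower bound}
We take $S_k=k^\eps$ for a small $\eps$, and give the $k$th job from the end a size roughly proportional to $1/k$. The job sizes are tapered at both ends of the range. The cost of the taper is controlled by the following lemma, which is proved in the appendix.

\begin{lem}\label{lem:taper}
There is an absolute constant $K_1$ such that every $1$-Lipschitz function $F:\R\to[0,\infty)$ satisfies
\[
e^{-h}\int_z^{z+h}F^2\leq\frac1e\int_z^{z+1}F^2+K_1,\qquad z\in\R,\ h\geq0.
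\]
\end{lem}

Below, $m$ is large and all implied constants are absolute. Set
\[
\eps=\frac1{8\log\log m}\leq\frac14,\qquad z_k=\eps\log k,\qquad Z=z_m\geq1,
\]
and
\[
F(z)=1+\big(\min\{z,Z-z\}\big)^+,\qquad H(z)=\int_z^{z+1}F^2.
\]
For $1\leq k\leq m$ define
\[
s_k=k^\eps-(k-1)^\eps,\qquad q_k=\int_{z_k}^{z_{k+1}}F^2=\eps\int_k^{k+1}\frac{F(\eps\log x)^2}{x}\,dx.
\]
The speeds decrease by concavity. The last integrand decreases because $F\geq1$, $|F'|\leq1$ and $2\eps<1$. Hence $q_k$ decreases as well. The jobs arrive in the order $q_m,q_{m-1},\dots,q_1$. Let $\omega_i$ be the optimum just after the arrival of $q_i$.

Consider an $R$-competitive randomised algorithm. For each outcome, apply \eqref{eq:criterion} to the set of all jobs, with $\tau_j$ equal to the algorithm's makespan after $j$ jobs. Taking expectations gives
\begin{equation}\label{eq:lower}
R\sum_{i=1}^ms_i\omega_i\geq\sum_{i=1}^mq_i\geq I,\qquad\text{where }I:=\int_0^ZF^2\geq\frac{Z^3}{12}.
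\end{equation}

We claim that
\begin{equation}\label{eq:omega}
i^\eps\omega_i\leq H(z_i)/e+O(1),\qquad1\leq i\leq m.
\end{equation}
By Lemma \ref{lem:opt}, $\omega_i=k^{-\eps}(q_i+\dots+q_{i+k-1})$ for some $1\leq k\leq m-i+1$. Put $h=z_{i+k}-z_i>0$. Then $k=ie^{h/\eps}(1-e^{-h/\eps})$, so that
\[
i^\eps\omega_i=(1-e^{-h/\eps})^{-\eps}\,e^{-h}\int_{z_i}^{z_i+h}F^2.
\]

\textit{Case 1: $h\geq1/4$.} Here $e^{-h/\eps}\leq(\log m)^{-2}$, so the first factor is at most $1+2(\log m)^{-2}$. Since $H\leq(1+Z)^2\leq(\log m)^2$, Lemma \ref{lem:taper} gives \eqref{eq:omega}.

\textit{Case 2: $h<1/4$.} From $(1-e^{-t})^{-1}\leq1+1/t$ we see that the first factor is at most $(1+\eps/h)^\eps\leq1+\eps^2/h$. The function $F$ takes the value $\sqrt{H(z_i)}$ somewhere on $[z_i,z_i+1]$, so it is at most $\sqrt{H(z_i)}+1$ on that interval. Therefore
\[
i^\eps\omega_i\leq(h+\eps^2)\big(\sqrt{H(z_i)}+1\big)^2\leq\tfrac5{16}\big(\sqrt{H(z_i)}+1\big)^2.
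\]
As $5/16<1/e$, this gives \eqref{eq:omega} again.

It remains to sum. Since $H(0)\leq4$, we have $s_1\omega_1=O(1)$. For $i\geq2$,
\[
s_ii^{-\eps}=1-e^{-(z_i-z_{i-1})}\leq z_i-z_{i-1}\leq\frac{\eps}{i-1}.
\]
In particular $\sum_{i\geq2}(z_i-z_{i-1})^2\leq1$. Moreover $|H'(z)|=|F(z+1)^2-F(z)^2|\leq2+Z$. Hence
\[
\sum_{i=2}^m(z_i-z_{i-1})H(z_i)\leq\int_0^ZH+2+Z\leq\int_0^{Z+1}F^2+2+Z=I+3+Z.
\]
Together with \eqref{eq:omega} this shows that $\sum_is_i\omega_i\leq I/e+O(Z)$. By \eqref{eq:lower}, $R\geq e-O(Z^{-2})$. Since $Z=\log m/(8\log\log m)$, the proof of Theorem \ref{thm:pre} is complete.\qed

\subsection{Proof of Theorem \ref{thm:non}}
\subsubsection{The upper bound}
Let $\hat T_j$ be the least $T>0$ such that
\begin{equation}\label{eq:hall}
\sum_{l\leq j:\ p_l>Ts_{k+1}}p_l\leq TS_k,\qquad k=0,\dots,m.
\end{equation}
The left-hand side is a non-increasing, right-continuous step function of $T$ with at most $j$ jumps. So \eqref{eq:hall} holds exactly for $T\geq\hat T_j$, and $\hat T_j$ can be computed in polynomial time. It is non-decreasing in $j$, and the case $k=0$ gives $p_j\leq\hat T_js_1$. In a non-preemptive schedule of makespan $T$, the jobs counted in \eqref{eq:hall} lie on the first $k$ machines. Hence $\hat T_j$ is at most the non-preemptive optimum of the first $j$ jobs.

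\begin{prop}\label{prop:slowest}
Let $\rho>1$ and $R=\rho+\rho/\log\rho$. Assign each job $j$ to the machine of largest index whose load, including job $j$, is at most $R\hat T_j$. Then such a machine always exists.
\end{prop}
\begin{proof}
For each guess $\lambda>0$ define
\[
M_j^\lambda(k)=\sum\big\{p_l:\ l\leq j,\ \hat T_l\leq\lambda<\rho\hat T_l,\ p_l>\lambda s_{k+1}\big\},\qquad k=0,\dots,m.
\]
This function is non-decreasing in $k$ and in $j$. If it is not identically zero, apply \eqref{eq:hall} with $T=\lambda$ to the last $l\leq j$ for which $\hat T_l\leq\lambda$. This shows that $M_j^\lambda(k)\leq\lambda S_k$. We can therefore average the shadows:
\[
\Phi_j=\frac1{\log\rho}\int_0^\infty\Sh^{\lambda S}(M_j^\lambda)\,\frac{d\lambda}\lambda,\qquad\Phi_0=0.
\]
The integrand vanishes unless $\hat T_1\leq\lambda<\rho\hat T_j$. By Lemma \ref{lem:first}(i), $\Phi_j(0)=0$ and
\begin{equation}\label{eq:slope}
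\Phi_j(l)-\Phi_j(k)\leq\frac{\rho}{\log\rho}\,\hat T_j(S_l-S_k),\qquad k\leq l.
\end{equation}
Let $\kappa_j=\max\{i:p_j\leq\rho\hat T_js_i\}\in\{1,\dots,m\}$. For $k\geq\kappa_j$, the difference $M_j^\lambda(k)-M_{j-1}^\lambda(k)$ equals $p_j$ if $\lambda\in[\hat T_j,\rho\hat T_j)$ and equals $0$ otherwise. Parts (ii) and (iii) of Lemma \ref{lem:first} now give
\begin{equation}\label{eq:increment}
\Phi_j\geq\Phi_{j-1},\qquad\Phi_j(k)=\Phi_{j-1}(k)+p_j\quad\text{for }k\geq\kappa_j.
\end{equation}

Send any job for which no machine exists to a fictitious machine $0$. Let $B_j(k)$ be the total work on machines $0,\dots,k$ after $j$ jobs. We show by induction that $B_j\leq\Phi_j$. This gives $B_j(0)=0$, as required.

The case $j=0$ is trivial. Suppose that $B_{j-1}\leq\Phi_{j-1}$ and that job $j$ goes to machine $i\geq0$. If $k<i$, then $B_j(k)=B_{j-1}(k)\leq\Phi_j(k)$. If $k\geq\kappa_j$, then $B_j(k)\leq B_{j-1}(k)+p_j\leq\Phi_j(k)$ by \eqref{eq:increment}.

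Finally let $i\leq k<\kappa_j$. The job did not fit on any machine $l$ with $k<l\leq\kappa_j$. The work of such a machine therefore exceeds
\[
R\hat T_js_l-p_j\geq(R-\rho)\hat T_js_l=\frac\rho{\log\rho}\,\hat T_js_l.
\]
Using the inequality already proved at $\kappa_j$, and then \eqref{eq:slope}, we obtain
\[
B_j(k)\leq\Phi_j(\kappa_j)-\frac\rho{\log\rho}\,\hat T_j(S_{\kappa_j}-S_k)\leq\Phi_j(k).\qedhere
\]
\end{proof}

Since $\hat T_j$ is non-decreasing, all loads after $j$ jobs are at most $R\hat T_j$. The choice $\log\rho=1/\varphi$ gives $R=(1+\varphi)e^{1/\varphi}=\varphi^2e^{1/\varphi}$. This proves Theorem \ref{thm:non}(i).

\begin{rem}
The weight $d\lambda/(\lambda\log\rho)$ is the intensity of a randomly shifted geometric sequence of guesses, as used in the randomised algorithms of \cite{BCK,ES09}. Here the averaging is applied to the potentials of the shadows and occurs only in the analysis.
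\end{rem}

\subsubsection{The lower bound for randomised algorithms}\label{sec:rand}
We separate the speeds so widely that the machines imitate the hierarchy of \cite{BFN}. Fix $\beta>1$ and $A,\xi>0$ such that
\begin{equation}\label{eq:A}
kA+\xi<\frac{\beta^k}{\beta-1},\qquad k=1,2,\dots.
\end{equation}
Let $L\geq1$ and $K\geq2$ be integers. For $0\leq\ell\leq L$ put
\[
u_\ell=\beta^{-\ell},\qquad c_\ell=u_\ell-u_{\ell+1},\qquad\theta_\ell=\frac{\beta^{\ell+1}}{(\beta-1)A},
\]
with the convention $u_{L+1}=0$. Then
\begin{equation}\label{eq:products}
c_\ell\theta_\ell=\frac1A\quad(\ell<L),\qquad u_L\theta_{L-1}=\frac1{(\beta-1)A}.
\end{equation}
\textit{Class} $\ell$ consists of $m_\ell=K^{L+1-\ell}$ machines of speed $\sigma_\ell=c_\ell/m_\ell$. Thus classes $\ell,\dots,L$ have total speed $u_\ell$.

The jobs arrive in \textit{batches} $\ell=0,\dots,L-1$. Batch $\ell$ consists of $\lfloor1/y_\ell\rfloor$ jobs of size $y_\ell=\xi_\ell\theta_\ell\sigma_\ell$, where $\xi_\ell\in\{\xi,\frac45\xi\}$. We let $K\to\infty$ with $\beta,A,\xi,L$ fixed, and implied constants may depend on these four parameters. The total size of each batch is at most $1$ and tends to $1$. The next lemma is proved in the appendix.

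\begin{lem}\label{lem:offline}
If $K$ is large enough, then for every $t<L$ and every choice of the $\xi_\ell$, batches $0,\dots,t$ have a non-preemptive schedule of makespan at most $\theta_t$.
\end{lem}

Take $\xi_\ell=\xi$ for all $\ell$. Let $\tau_\ell$ be the makespan of an $R$-competitive randomised algorithm after batch $\ell$, with $\tau_{-1}=0$. By Lemma \ref{lem:offline}, $\E\tau_\ell\leq R\theta_\ell$.

During $(\tau_{\ell-1},\tau_\ell)$ only jobs of batches $\ell,\dots,L-1$ run. There are $O(m_\ell)$ of them, and each machine of a class below $\ell$ has speed at most $1/(Km_\ell)$. The total speed in use is therefore at most $u_\ell+O(1/K)$. Summation by parts gives
\[
L-o(1)\leq\sum_{\ell<L}c_\ell\tau_\ell+\big(u_L+O(1/K)\big)\tau_{L-1}.
\]
Take expectations, use \eqref{eq:products} and let $K\to\infty$. We find that
\[
L\leq\frac RA\Big(L+\frac1{\beta-1}\Big),
\]
and so $R\geq A$, because $L$ is arbitrary.

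Since $\beta^k\geq ek\log\beta$, condition \eqref{eq:A} holds for any $A<e\log\beta/(\beta-1)$ once $\xi$ is small enough. Letting $\beta\downarrow1$ proves Theorem \ref{thm:non}(ii).

\subsubsection{The lower bound for deterministic algorithms}
We use the construction of Section \ref{sec:rand} with
\[
\beta=1.05,\qquad A=2.6,\qquad\xi=1,
\]
and choose the $\xi_\ell$ in response to the algorithm. To check \eqref{eq:A}, note that the increment of $20\beta^k-2.6k$ from $k$ to $k+1$ is $\beta^k-2.6$. Since $\beta^{19}<2.6<2.653<\beta^{20}$, the minimum is attained at $k=20$, and it exceeds $53.06-52>1$.

Suppose that a deterministic algorithm is $R$-competitive with $R<\beta A=2.73$. Just before batch $\ell$, all loads are at most $R\theta_\ell/\beta$. A machine of class $\ell$ then has load $(R-g)\theta_\ell$ for some $g\in[R/21,R]$. Batch $\ell$ adds an integer multiple of $\xi_\ell\theta_\ell$ to this load, and the result cannot exceed $R\theta_\ell$. So the load after the batch is at most
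\[
\big(R-(g\bmod\xi_\ell)\big)\theta_\ell,\qquad\text{where }g\bmod x=g-x\lfloor g/x\rfloor.
\]
Consider
\[
w(g)=\tfrac13(g\bmod1)+\tfrac23\big(g\bmod\tfrac45\big),\qquad0\leq g<3.
\]
We have $w(g)=g$ for $g<4/5$, and $w$ increases between its jumps. The jumps occur at $\frac45,1,\frac85,2,\frac{12}5$, where $w$ takes the values $\frac4{15},\frac2{15},\frac3{15},\frac4{15},\frac2{15}$. Since $R/21<0.13<2/15$, it follows that $w\geq R/21$ on $[R/21,R]$.

Average this inequality over the machines of class $\ell$. For at least one $\xi_\ell\in\{1,\frac45\}$, the mean of $g\bmod\xi_\ell$ is then at least $R/21$, and we make that choice. After batch $\ell$, the total work of class $\ell$ is at most
\[
c_\ell\theta_\ell\Big(R-\frac R{21}\Big)=\frac R{\beta A}.
\]
For large $K$ no later job is assigned to class $\ell$. Indeed, its processing time there tends to infinity with $K$, whereas all loads stay at most $R\theta_{L-1}$. Class $L$ receives work at most $Ru_L\theta_{L-1}$. Adding up and letting $K\to\infty$ gives
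\[
L\leq\frac{LR}{\beta A}+\frac R{(\beta-1)A}.
\]
This is false for large $L$, and the proof of Theorem \ref{thm:non} is complete.\qed

\section{Appendix}
\begin{proof}[Proof of Lemma \ref{lem:taper}]
We may assume that $z=0$ and $h\neq1$. Let $y=(\int_0^1F^2)^{1/2}$. Since $F$ takes the value $y$ on $[0,1]$, we have $|F-y|\leq1+h$ between $1$ and $h$. Hence
\[
\int_0^hF^2=hy^2+\int_1^h(F^2-y^2)\leq hy^2+2y|h^2-1|+|h-1|(1+h)^2.
\]
Put $D(h)=e^{h-1}-h>0$. Then
\begin{align*}
e^{-h}\int_0^hF^2-\frac{y^2}e
&\leq e^{-h}\big\{-D(h)y^2+2y|h^2-1|+|h-1|(1+h)^2\big\}\\
&\leq e^{-h}\Big\{\frac{(h^2-1)^2}{D(h)}+|h-1|(1+h)^2\Big\}.
\end{align*}
The last expression extends continuously to $h=1$, since $D(h)\sim(h-1)^2/2$ there, and it tends to $0$ as $h\to\infty$. It is therefore bounded on $[0,\infty)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:offline}]
Treat the batches in the order $t,t-1,\dots,0$. Put each job of batch $\ell$ on any machine of classes $\ell,\dots,L$ on which it finishes by time $\theta_t$. Suppose that this procedure first fails at a job of batch $\ell$. Then each of these machines has unused capacity smaller than $y_\ell$, and there are at most $m_\ell K/(K-1)$ of them. The work placed so far is at most $k:=t-\ell+1$. By \eqref{eq:products},
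\[
k>\theta_tu_\ell-\xi\theta_\ell c_\ell\frac K{K-1}=\frac1A\Big(\frac{\beta^k}{\beta-1}-\xi\frac K{K-1}\Big).
\]
Only the values $1\leq k\leq L$ occur, and \eqref{eq:A} is strict. This is a contradiction for all sufficiently large $K$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AAFPW} J. Aspnes, Y. Azar, A. Fiat, S. Plotkin and O. Waarts. On-line routing of virtual circuits with applications to load balancing and machine scheduling. \textit{J. ACM}, 44:486--504, 1997.
\bibitem{BFN} A. Bar-Noy, A. Freund and J. Naor. On-line load balancing in a hierarchical server topology. \textit{SIAM J. Comput.}, 31:527--549, 2001.
\bibitem{BDN} E. Bayraktar, S. Deng and D. Norgilas. A potential-based construction of the increasing supermartingale coupling. arXiv preprint, 2021.
\bibitem{BHN} M. Beiglb\"ock, D. Hobson and D. Norgilas. The potential of the shadow measure. \textit{Electron. Commun. Probab.}, 27, paper no. 16, 2022.
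\bibitem{BJ} M. Beiglb\"ock and N. Juillet. On a problem of optimal transport under marginal martingale constraints. \textit{Ann. Probab.}, 44:42--106, 2016.
\bibitem{BCK} P. Berman, M. Charikar and M. Karpinski. On-line load balancing for related machines. \textit{J. Algorithms}, 35:108--121, 2000.
\bibitem{BD} \'E. Brunet and B. Derrida. Shift in the velocity of a front due to a cutoff. \textit{Phys. Rev. E}, 56:2597--2604, 1997.
\bibitem{CVW} B. Chen, A. van Vliet and G. J. Woeginger. An optimal algorithm for preemptive on-line scheduling. \textit{Oper. Res. Lett.}, 18:127--131, 1995.
\bibitem{Eb} T. Ebenlendr. \textit{Combinatorial algorithms for online problems: semi-online scheduling on related machines}. PhD thesis, Charles University, Prague, 2011.
\bibitem{EJS} T. Ebenlendr, W. Jawor and J. Sgall. Preemptive online scheduling: optimal algorithms for all speeds. \textit{Algorithmica}, 53:504--522, 2009.
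\bibitem{ES09} T. Ebenlendr and J. Sgall. Optimal and online preemptive scheduling on uniformly related machines. \textit{J. Sched.}, 12:517--527, 2009.
\bibitem{ES15} T. Ebenlendr and J. Sgall. A lower bound on deterministic online algorithms for scheduling on related machines without preemption. \textit{Theory Comput. Syst.}, 56:73--81, 2015.
\bibitem{EpS} L. Epstein and J. Sgall. A lower bound for on-line scheduling on uniformly related machines. \textit{Oper. Res. Lett.}, 26:17--22, 2000.
\bibitem{GS} T. Gonzalez and S. Sahni. Preemptive scheduling of uniform processor systems. \textit{J. ACM}, 25:92--101, 1978.
\bibitem{HLS} E. C. Horvath, S. Lam and R. Sethi. A level algorithm for preemptive scheduling. \textit{J. ACM}, 24:32--43, 1977.
\bibitem{NW} M. Nutz and R. Wang. The directional optimal transport. \textit{Ann. Appl. Probab.}, 32:1400--1420, 2022.
\end{thebibliography}
\end{document}
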